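\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BK}{\operatorname{BK}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[Asymptotic cones and positive bisectional curvature]
{Non-polar and Non-conical Asymptotic Cones of Positively Curved K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The asymptotic cones of a complete K\"ahler manifold with positive bisectional curvature are metric cones when the volume growth is maximal. We show that this fails without the volume hypothesis, in every complex dimension $n\ge2$. 1. There are examples on $\C^n$, with volume growth as close to maximal as we like, that have a non-polar asymptotic cone and asymptotic cones of different dimensions. 2. For every $\nu\in(n,2n)$ there is an example with volume growth $r^\nu$ for which no asymptotic cone is a metric cone or an Alexandrov space. In particular, a collapsed limit under a lower bound on bisectional curvature can have a point at which no tangent cone is a metric cone.
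\end{abstract}
\maketitle

\section{Introduction}

Yau \cite{Yau91} conjectured that $\C^n$ is the only noncompact complex manifold carrying a complete K\"ahler metric of positive bisectional curvature. Liu \cite{Liu19} proved this under maximal volume growth by studying the tangent cones at infinity, and a proof in the general case has recently appeared in \cite{OAI26}. This paper concerns the large scale shape of the metric, which the complex structure does not determine.

\begin{definition}
Let $(M,g)$ be complete and noncompact with $\operatorname{Ric}\ge0$, and let $o\in M$. An \emph{asymptotic cone} of $M$ is a pointed Gromov--Hausdorff limit $(X,o_\infty)$ of $(M,r_j^{-2}g,o)$, where $r_j\to\infty$. It is \emph{polar} if every point of $X$ lies on a ray issuing from $o_\infty$.
\end{definition}

A metric cone with vertex $o_\infty$ is polar. The known positive results are the following.

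\begin{theorem}[\cite{Kas88}, \cite{CC96}, Proposition 6.1 in \cite{Lot21}]\label{known}
Let $(M,g)$ be complete and noncompact.

(1) If the sectional curvature is nonnegative, the asymptotic cone is unique and is a metric cone.

(2) If $\operatorname{Ric}\ge0$ and the volume growth is maximal, every asymptotic cone is a metric cone.

(3) If $M$ is K\"ahler of complex dimension $n$, with nonnegative bisectional curvature and maximal volume growth, every asymptotic cone is a K\"ahler cone biholomorphic to $\C^n$.
\end{theorem}

The volume hypothesis in (2) is needed. Cheeger--Colding \cite{CC97} gave collapsed examples that are not metric cones, Menguy \cite{Men00} constructed non-polar limits, and Pan--Wei \cite{PW22} found cones of non-integer Hausdorff dimension. Polarity has topological consequences, see Sormani \cite{Sor00}. Among K\"ahler manifolds, non-unique asymptotic cones were found by Hattori \cite{Hat17} in the collapsed Ricci-flat case and by Dai--Zhang \cite{DZ26} under $\operatorname{Ric}\ge0$ and maximal volume growth. These results concern Ricci curvature.

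Nonnegative bisectional curvature lies between the hypotheses of (1) and (2), and much of its theory needs no volume assumption. Busemann functions are plurisubharmonic \cite{Wu79}, the three-circle theorem holds \cite{Liu16}, and there is a triangle comparison theorem \cite{Lot21}. Moreover, for the $U(n)$-invariant examples of Wu--Zheng \cite{WZ11}, the asymptotic cone is always a metric cone. This leads to the following question.

\begin{question}\label{Q}
Let $M$ be a complete noncompact K\"ahler manifold with nonnegative, or positive, bisectional curvature. Must every asymptotic cone of $M$ be a metric cone? Must it at least be polar?
\end{question}

We have not seen this stated as a conjecture, and we know of no earlier answer beyond the cases above. In complex dimension one the answer is yes, by Theorem \ref{known} (1). We show that both parts have a negative answer in all higher dimensions.

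\begin{theorem}\label{thm:A}
Let $n\ge2$, and let $\varepsilon(r)$ be any positive function tending to $0$ as $r\to\infty$. There is a complete K\"ahler metric on $\C^n$ with positive bisectional curvature such that:

(1) $\Vol B(0,r)\ge\varepsilon(r)\,r^{2n}$ for all large $r$.

(2) One asymptotic cone is homeomorphic to $[0,\infty)^n$, is not polar, and is not a metric cone for any choice of vertex.

(3) Another asymptotic cone is a half-line.
\end{theorem}

Thus no weaker lower bound on volume growth can replace maximal volume growth in Theorem \ref{known} (3). By Chen--Zhu \cite{CZ05}, positive bisectional curvature forces volume growth at least $r^n$. Our second result shows that at every exponent strictly between $n$ and $2n$, the cone structure can fail along all sequences of scales.

\begin{theorem}\label{thm:B}
Let $n\ge2$ and $n<\nu<2n$. There is a complete K\"ahler metric on $\C^n$ with positive bisectional curvature, and a pointed metric space $(X,o_\infty)$ homeomorphic to $[0,\infty)^n$, such that:

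(1) $C^{-1}r^\nu\le\Vol B(0,r)\le Cr^\nu$ for $r\ge1$.

(2) The asymptotic cones are exactly the rescalings of $X$, and $X$ is isometric to a nontrivial rescaling of itself by a map fixing $o_\infty$.

(3) $X$ is not a metric cone for any choice of vertex, and it has no lower curvature bound in the sense of Alexandrov near $o_\infty$.
\end{theorem}

By (2), every tangent cone of $X$ at $o_\infty$ is again a rescaling of $X$. So we obtain a local statement, in contrast with the noncollapsed theory of \cite{CC97,Lot21}.

\begin{corollary}
For each $n\ge2$, there is a pointed Gromov--Hausdorff limit of complete K\"ahler $n$-folds with positive bisectional curvature having a point at which no tangent cone is a metric cone.
\end{corollary}

All the examples are invariant under the torus $T^n$. On a K\"ahler cone the bisectional curvature vanishes in the radial direction, which leaves little room for perturbation. One gains strict positivity by letting the growth order of the coordinate functions increase. Under maximal volume growth these orders are bounded, and the gain disappears at infinity. Without it, a definite gain is available at infinitely many scales, and we spend it on perturbations that survive in the limit. For Theorem \ref{thm:A} the perturbation is a small lens followed by a long paraboloid. The cross-section is then reopened by a slow deformation, in the spirit of the Riemannian construction of Colding--Naber \cite{CN13}.

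Section \ref{sec:2} contains the curvature formulas and a convergence criterion. Theorem \ref{thm:A} is proved in Section \ref{sec:3} and Theorem \ref{thm:B} in Section \ref{sec:4}. Some remaining questions are collected in Section \ref{sec:5}.

\section{Preliminary results}\label{sec:2}

\subsection{Toric metrics}
We use the symplectic coordinates of Guillemin \cite{Gui94} and Abreu \cite{Abr03}. A function $u(y)$ with $D^2u>0$ on an open subset of $\R^m$ defines, on the product of that set with a torus, the K\"ahler metric
\[
g_u=\tfrac12u_{ij}\,dy_i\,dy_j+2u^{ij}\,d\theta_i\,d\theta_j,\qquad \omega=\sum dy_i\wedge d\theta_i .
\]
Put $x_i=\partial u/\partial y_i$. Then $z_i=e^{x_i/2+\sqrt{-1}\theta_i}$ are holomorphic coordinates, and $\omega=\sqrt{-1}\partial\bar\partial\varphi$, where $\varphi(x)$ is the Legendre transform of $u$.

We write $\BK(Z,W)=R(Z,\bar Z,W,\bar W)$, and we say that $u$ is \emph{positively curved} on a set if $g_u$ has positive bisectional curvature over it. This property is unchanged by adding affine functions, and by the substitution $u\mapsto Cu(\Lambda\,\cdot)$, which changes $g_u$ by a local homothety. On compact subsets of the domain it is open in the $C^4$ topology.

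Let $P=[0,\infty)^n$, with interior $P^\circ$. Put $s=\sum y_i$ and $p=y/s$, so that $p$ lies in the standard simplex $\Sigma$. Let
\[
G_0=\sum\frac{dy_i^2}{y_i}=\frac{ds^2}{s}+s\sum\frac{dp_i^2}{p_i}.
\]
We call $u$ \emph{admissible} if $f=u-\sum y_i\log y_i$ is smooth on $P$ and $D^2u\ge\frac12G_0$ on $P^\circ$.

\begin{lemma}\label{adm}
If $u$ is admissible, then $g_u$ extends to a complete K\"ahler metric on $\C^n$, and $\Vol\{s\le S\}=(2\pi S)^n/n!$.
\end{lemma}

\begin{proof}
Write $f_i,f_{ij}$ for the derivatives of $f$. We have $z_i=e^{(1+f_i)/2}\sqrt{y_i}\,e^{\sqrt{-1}\theta_i}$, so the map $(\sqrt{y_i}e^{\sqrt{-1}\theta_i})\mapsto(z_i)$ is a smooth self-map of $\C^n$. Its Jacobian is $e^{\sum(1+f_i)}\det(\delta_{ij}+y_if_{ij})$, and the determinant is at least $2^{-n}$.

Let $\partial_s$ denote differentiation at fixed $p$. Since $\partial_s^2u\ge1/(2s)$, we have $\max_ix_i\ge\partial_su\ge\frac12\log s-C$ for $s\ge1$. So the map is proper, and hence a diffeomorphism.

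In the coordinates $z$, the form $\omega$ is smooth and nondegenerate. It is of type $(1,1)$ and positive on a dense set, so it is K\"ahler. Completeness follows from $|\nabla s|^2\le4s$. The volume form is $dy\,d\theta$.
\end{proof}

The same formulas show that the metric depends smoothly on $f$, locally and up to the coordinate hyperplanes.

\subsection{Two curvature formulas}
The first is the curvature formula for a K\"ahler quotient of a product of surfaces by a circle (compare \cite{Kob87}). We identify the vector $\sum a_iz_i\partial_{z_i}$ with $\xi=(D^2\varphi)a\in\C^m$. Its squared norm is $D^2u(\xi,\bar\xi)$.

\begin{lemma}\label{sum}
Let $\ell_0,\dots,\ell_m$ be affine functions on $\R^m$ whose differentials span and satisfy $\sum\epsilon_k\,d\ell_k=0$, where $\epsilon_k=\pm1$. Let $u=\sum\phi_k(\ell_k)$, with $h_k=1/\phi_k''>0$. Write $\xi_k=d\ell_k(\xi)$ and
\[
q(\xi,\eta)=\sum_k\epsilon_k\frac{h_k'}{h_k}\,\xi_k\bar\eta_k .
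\]
Then
\begin{equation}\label{eq:sum}
\BK(\xi,\eta)=\sum_k\frac{-h_k''}{h_k^2}|\xi_k|^2|\eta_k|^2+\frac{q(\xi,\xi)\,q(\eta,\eta)+|q(\xi,\eta)|^2}{\sum_kh_k}.
\end{equation}
\end{lemma}

\begin{proof}
In the coordinates $\log z_i$,
\begin{equation}\label{eq:curv}
R_{i\bar jk\bar l}=-\varphi_{ijkl}+\varphi^{ab}\varphi_{ika}\varphi_{jlb}.
\end{equation}
Differentiate $D^2\varphi=(D^2u)^{-1}$ twice and substitute. This gives
\[
\BK(\xi,\eta)=D^4u(\xi,\bar\xi,\eta,\bar\eta)-\langle D^3u(\xi,\bar\xi,\cdot),D^3u(\eta,\bar\eta,\cdot)\rangle-|D^3u(\xi,\bar\eta,\cdot)|^2,
\]
where covectors are measured by the metric dual to $D^2u$. For our $u$,
\[
\Big|\sum c_k\,d\ell_k\Big|^2=\min_t\sum h_k|c_k+t\epsilon_k|^2=\sum h_k|c_k|^2-\frac{|\sum\epsilon_kh_kc_k|^2}{\sum h_k}.
\]
Now use $h_k\phi_k'''=-h_k'/h_k$ and $\phi_k''''-2h_k(\phi_k''')^2=-h_k''/h_k^2$.
\end{proof}

The second formula is for the Calabi ansatz \cite{Cal79,HS02}. Let $v$ be a function with $D^2v>0$ on the interior of $\Sigma$, and let
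\[
u=U(s)+s\,v(p),\qquad \Theta=1/U''>0,\qquad D^2u=\frac{ds^2}{\Theta}+s\,D^2v .
\]
Let $e$ be the unit $(1,0)$-vector along the gradient of $s$. We identify $e^\perp$ with the tangent space of the base metric $g_v$, so that $|X|^2=s|X|_v^2$.

\begin{lemma}\label{calabi}
For $Z=\alpha e+X$ and $W=\beta e+Y$, with $X,Y\perp e$,
\begin{equation}\label{eq:calabi}
\begin{split}
\BK(Z,W)={}&-\Theta''|\alpha\beta|^2+\frac{\Theta-s\Theta'}{s^2}|\alpha Y+\beta X|^2\\
&+s\BK_v(X,Y)-\Theta\big(|X|_v^2|Y|_v^2+|\langle X,Y\rangle_v|^2\big).
\end{split}
\end{equation}
If $\Theta=as$, then $R(e,\cdot,\cdot,\cdot)=0$.
\end{lemma}

\begin{proof}
The Legendre transform of $u$ gives the local potential $F(w_0+\bar w_0+\psi(w))$. Here $\psi$ is a potential for $g_v$, $F'=s$ and $F''=\Theta$. At a given point we may take $\psi=|w|^2+O(|w|^4)$. Then $g_{0\bar0}=\Theta$ and $g_{i\bar j}=s\delta_{ij}$. Up to the K\"ahler symmetries, the only nonzero curvature components are
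\begin{gather*}
R_{0\bar00\bar0}=-\Theta^2\Theta'',\qquad R_{0\bar0i\bar j}=\Theta(\Theta/s-\Theta')\delta_{ij},\\
R_{i\bar jk\bar l}=sR^v_{i\bar jk\bar l}-\Theta(\delta_{ij}\delta_{kl}+\delta_{il}\delta_{kj}).\qedhere
\end{gather*}
\end{proof}

The three expressions $\alpha\beta$, $\alpha Y+\beta X$ and $|X||Y|$ all vanish only if $Z=0$ or $W=0$.

\subsection{Collapsing to the orbit space}
Let $u$ be admissible, and let $\Lambda_j,\rho_j\to\infty$ with $\Lambda_j/\rho_j^2\to0$. Put
\[
G_j=D^2\big(\rho_j^{-2}u(\Lambda_j\,\cdot)\big),\qquad A_N=P^\circ\cap\{N^{-1}\le s\le N\}.
\]
Let $G$ be a Riemannian metric on $P^\circ$. Denote the length metrics of $G_j$ and $G$ by $d_j$ and $d$.

\begin{lemma}\label{conv}
Suppose that:

(a) $G_j\to G$ locally uniformly in $P^\circ$.

(b) On each $A_N$ we have $G\ge C_N^{-1}\sum dy_i^2$, and $(1-o(1))G\le G_j\le C_NG_0$ as $j\to\infty$.

(c) As $N\to\infty$, both $\diam_d\{s\le N^{-1}\}$ and $\limsup_j\diam_{d_j}\{s\le N^{-1}\}$ tend to $0$, and $d(\{s\le1\},\{s\ge N\})\to\infty$.

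Then the completion of $(P^\circ,d)$ is homeomorphic to $P$, and it is the pointed Gromov--Hausdorff limit of $(\C^n,2\rho_j^{-2}g_u,0)$.
\end{lemma}

\begin{proof}
By (a) and (b), both $d$ and $d_j$ are bounded by $C_N'|y-y'|^{1/2}$ on the convex set $A_N$. Together with the lower bound in (b) and with (c), this identifies the completion with $P$. It also shows that the $d_j$ are asymptotically equicontinuous on bounded sets.

By (a), $\limsup d_j\le d$. For the reverse inequality, take an almost minimizing $d_j$-curve between two fixed points. By (b) and (c) it stays in $\{s\le N\}$ for a fixed large $N$. Replace the part between its first and last visits to $\{s\le N^{-1}\}$ by a $d$-short curve, and apply (b) to the rest. Letting $j\to\infty$ and then $N\to\infty$ gives $d\le\liminf d_j$. Hence $d_j\to d$ uniformly on bounded sets.

In the coordinates $(y/\Lambda_j,\theta)$ we have $2\rho_j^{-2}g_u=G_j+4(\Lambda_j/\rho_j^2)^2G_j^{-1}$. So $(P,d_j)$ is the orbit space. The orbits over $A_N$ have diameter $O(\Lambda_j/\rho_j^2)$, and those over $\{s\le N^{-1}\}$ lie in a small ball about the origin.
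\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:3}

Throughout this section,
\[
c=\frac1{8(n+1)},\qquad \Theta_*(s)=\frac{s}{1+s}.
\]
For $\kappa\ge0$ define functions on $\Sigma$ by
\[
v_\kappa=v_0+\kappa v_*,\qquad v_0=\sum p_i\log p_i,\qquad v_*=\sum(1+p_i)\log(1+p_i).
\]
Each $v_\kappa$ defines a smooth K\"ahler metric on $\mathbb{CP}^{n-1}$ \cite{Abr03}.

\begin{lemma}\label{base}
Let $\Theta(0)=0$, $\Theta'(0)=1$ and $\Theta''<0$. The potential $U(s)+s\,v_\kappa(p)$ is positively curved at every level $s>0$ at which either $\kappa=0$ or
\begin{equation}\label{eq:star}
(1+\kappa)\,\Theta(s)/s\le2c .
\end{equation}
Moreover,
\begin{equation}\label{eq:base}
\BK_{v_\kappa}(X,Y)\ge\frac{8c}{1+\kappa}|X|_{v_\kappa}^2|Y|_{v_\kappa}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{sum} on $\Sigma$ to the $n$ functions $p_i$, with all signs positive. With $K=1+\kappa$,
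\[
h(t)=\Big(\frac1t+\frac{\kappa}{1+t}\Big)^{-1}=\frac tK+\frac{\kappa}{K^2}-\frac{\kappa}{K^2(1+Kt)} .
\]
So $h''\le0$, $h'\ge1/K$ and $h\le(1+t)/K$. Hence $q(\xi,\xi)\ge|\xi|^2/K$ and $\sum h(p_i)\le(n+1)/K$, which proves \eqref{eq:base}. For $\kappa=0$, formula \eqref{eq:sum} gives exactly $|X|^2|Y|^2+|\langle X,Y\rangle|^2$.

Strict concavity gives $s\Theta'<\Theta<s$. So the first two coefficients in \eqref{eq:calabi} are positive. The second line of \eqref{eq:calabi} is at least a positive multiple of $|X|^2|Y|^2$ in both cases. These bounds are uniform in $p$, so they also hold on the coordinate hyperplanes.
\end{proof}

The next lemma allows $\kappa$ to be increased at the cost of an arbitrarily small decrease of $\Theta'$.

\begin{lemma}\label{slow}
Let $0\le\kappa_-<\kappa_+$, $(1+\kappa_+)a\le2c$, $0<\delta<a/3$ and $S>0$. Fix a smooth function $k:\R\to[\kappa_-,\kappa_+]$ that equals $\kappa_-$ on $(-\infty,\frac13]$ and $\kappa_+$ on $[\frac23,\infty)$. For $\epsilon>0$ and $|b|\le2S$, put
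\begin{equation}\label{eq:slow}
\tau=\epsilon\log(s/S),\qquad \Theta=b+s(a-\delta+\delta\epsilon-\delta\tau),\qquad u=U(s)+s\,v_{k(\tau)}(p),
\end{equation}
where $U''=1/\Theta$. If $\epsilon$ is small enough, independently of $b$, then on $\{\frac13\le\tau\le\frac23\}$ the potential $u$ is positively curved, and $D^2u$ lies between $\frac34$ and $2$ times $ds^2/\Theta+s\,D^2v_{k(\tau)}$.
\end{lemma}

\begin{proof}
Fix a level $s_*$ with $\tau_*=\tau(s_*)\in[\frac13,\frac23]$, and replace $u$ by $u(s_*\,\cdot)/s_*$. Near $s=1$ the data become
\[
\Theta=b_*+s(a_*+\delta\epsilon-\delta\epsilon\log s),\qquad \kappa=k(\tau_*+\epsilon\log s),
\]
where $a_*=a-\delta-\delta\tau_*$ and $|b_*|\le2e^{-1/(3\epsilon)}$. Normalize $U(1)=U'(1)=0$. The metric then depends smoothly on $(\tau_*,\epsilon,b_*)$ near the compact hypersurface $\{s=1\}$. This gives the assertion on $D^2u$. It also shows that $b_*$ changes the curvature by $O(\epsilon^2)$, so we set $b_*=0$ and estimate the curvature up to such errors. All constants below are uniform in $\tau_*$.

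At $\epsilon=0$ we have $\Theta=a_*s$. By Lemma \ref{calabi} and \eqref{eq:base}, we have $R(e,\cdot,\cdot,\cdot)=0$ and $\BK(X,Y)\ge2c_1|X|^2|Y|^2$ on $e^\perp$, for some $c_1>0$. So for small $\epsilon$,
\begin{equation}\label{eq:rough}
R(e,\cdot,\cdot,\cdot)=O(\epsilon),\qquad \BK(X,Y)\ge c_1|X|^2|Y|^2\quad(X,Y\perp e).
\end{equation}
We claim that at $s=1$, for every vector $T$,
\begin{equation}\label{eq:fine}
\BK(e,T)=\big(\delta\epsilon+O(\epsilon^2)\big)|T|^2 .
\end{equation}

Let $V=\sum z_i\partial_{z_i}$, which is a multiple of $e$, and let $Q=R(V,\bar V,\cdot,\cdot)$. The tensor $Q$ vanishes identically at $\epsilon=0$. So its derivative $\dot Q$ at $\epsilon=0$ is the same whether it is computed at fixed $y$ or at fixed $x$. It depends linearly on
\[
\dot\varphi=-\dot u=-\dot U(s)-k'(\tau_*)\,s\log s\;v_*(p).
\]
The first term is the variation obtained by freezing $\kappa$. For that family, \eqref{eq:calabi} gives $\BK(e,T)=\delta\epsilon|T|^2$, because $-\Theta''=\Theta-\Theta'=\delta\epsilon$ at $s=1$. It remains to show that the second term contributes nothing to $\dot Q$.

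Put $L=\sum\partial/\partial x_i$ and $H=D^2\varphi$. By \eqref{eq:curv}, $Q=-L^2H+(LH)H^{-1}(LH)$. At $\epsilon=0$ we have $Ls=a_*s$ and $Lp=0$. Hence $Ly=a_*y$ and $LH=a_*H$. Therefore
\[
\dot Q=-(L-a_*)^2\dot H=-D^2\big((L-a_*)^2\dot\varphi\big).
\]
The operator $(L-a_*)^2$ annihilates $s\log s\;v_*(p)$. This proves the claim away from the coordinate hyperplanes, and it extends to them by continuity.

Now let $Z=\alpha e+X$, $W=\beta e+Y$ and $T=\alpha\beta e+\alpha Y+\beta X$. The symmetric product of $Z$ and $W$ is $e\odot T+X\odot Y$. By the K\"ahler symmetries, \eqref{eq:rough} and \eqref{eq:fine},
\[
\BK(Z,W)\ge(\delta\epsilon-C\epsilon^2)|T|^2-C\epsilon|T||X||Y|+c_1|X|^2|Y|^2 .
\]
For small $\epsilon$ the right side is a positive definite quadratic form in $|T|$ and $|X||Y|$.
\end{proof}

\textbf{Proof of Theorem \ref{thm:A}.}

\emph{Step 1: the limit space and its lens.}
Let $U_*''=1/\Theta_*$ and $u^0_\infty=U_*(s)+c\,s\,v_*(p)$. By Lemma \ref{sum}, the base potential $cv_*$ has bisectional curvature $8(|X|^2|Y|^2+|\langle X,Y\rangle|^2)$. Since $\Theta_*<s$, Lemma \ref{calabi} shows that $u_\infty^0$ is positively curved on $P^\circ$. Its Hessian is the warped product
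\[
G^0=dr^2+s\,g_\Sigma,\qquad g_\Sigma=c\sum\frac{dp_i^2}{1+p_i},\qquad r(s)=\int_0^s\Theta_*^{-1/2}.
\]
Here $r\sim s$ as $s\to\infty$.

Choose a nonzero smooth function $\zeta_0\ge0$ with compact support in $P^\circ\cap\{\frac14<s<\frac12\}$. Put $\zeta=t\zeta_0$ and $G=G^0+D^2\zeta$. For small $t>0$, the potential $u^0_\infty+\zeta$ is positively curved and $-\frac14G^0\le D^2\zeta\le\frac14G^0$. Let $(X_\infty,d)$ be the completion of $(P^\circ,G)$, with base point $0$. We claim that $X_\infty$ is not polar when $t$ is small.

Choose interior points $p^0,p^1\in\Sigma$ such that the half-line $\R_+p^0$ meets $\{\zeta_0>0\}$ and the half-line $\R_+p^1$ misses $\operatorname{supp}\zeta_0$. We regard $p^0,p^1$ as points of $\{s=1\}$. The radial segment from $0$ to $p^0$ has length
\[
\int_0^1\Big(\frac1{\Theta_*}+\partial_s^2\zeta\Big)^{1/2}ds\le r(1)+\frac12\int_0^1\sqrt{\Theta_*}\,\partial_s^2\zeta\,ds=r(1)+\frac12\int_0^1\big(\sqrt{\Theta_*}\big)''\zeta\,ds .
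\]
Since $\sqrt{\Theta_*}$ is strictly concave,
\begin{equation}\label{eq:short}
d(0,p^0)\le r(1)-\delta_0\qquad\text{for some }\delta_0>0 .
\end{equation}

A curve from $0$ to $p^1$ that misses $\operatorname{supp}\zeta_0$ has length at least $r(1)$. One that meets this compact set has $G^0$-length at least $r(1)+c_0$, where $c_0>0$ does not depend on $t$. Indeed, the radial segment is the only $G^0$-minimizer from $0$ to $p^1$. So for small $t$,
\begin{equation}\label{eq:long}
d(0,p^1)=r(1).
\end{equation}
We fix such a $t$.

Suppose that a unit speed ray $\sigma$ from $0$ passes through $p^1$. Let $r_\ell$ be the $r$-coordinate of $\sigma(\ell)$, so that $r_\ell\to\infty$. Since $G\ge dr^2$ on $\{s\ge1\}$, \eqref{eq:long} gives $\ell\ge r_\ell$ for large $\ell$.

On the other hand, let $I=\int_{r(1)}^{r_\ell}dr/s$, which tends to infinity with $\ell$. Join $p^0$ to $\sigma(\ell)$ by a curve $r\mapsto(r,p(r))$, where $p(r)$ runs along a shortest path in $\Sigma$ with speed $D/(Is)$. Here $D\le\diam\Sigma$ is the length of that path. The curve has length at most $r_\ell-r(1)+D^2/(2I)$. By \eqref{eq:short},
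\[
\ell=d(0,\sigma(\ell))\le r_\ell-\delta_0+o(1).
\]
This is a contradiction, so $X_\infty$ is not polar.

The level sets of $r$ have diameter $O(\sqrt r)$ at infinity, so the blow-down of $X_\infty$ is a half-line. A metric cone is isometric to its own blow-down. Hence $X_\infty$ is not a metric cone for any choice of vertex.

\emph{Step 2: a metric with infinitely many paraboloidal regions.}
Define $\lambda$ by $\lambda(r^2)=\frac4\pi(n!\,\varepsilon(r))^{1/n}$, so that $\lambda(s)\to0$. We construct smooth functions $\Theta(s)$ and $\kappa(s)$ on $[0,\infty)$, with $\Theta'>0$ and $\Theta''<0$.

We use the following elementary extension. Suppose that $\Theta$ has been defined on $[0,S]$, with $\Theta(0)=0$ and $\Theta'(0)=1$. Let $\widetilde\Theta$ satisfy
\[
\widetilde\Theta''<0,\qquad 0<\widetilde\Theta'(2S)<\Theta'(S),\qquad 0\le\widetilde\Theta(2S)\le2S .
\]
By interpolating the derivatives on $[S,2S]$, we can continue $\Theta$ with $\Theta''<0$ so that $\Theta=\widetilde\Theta+b$ beyond $2S$. The constant satisfies $|b|\le2S$.

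Start with $\Theta=\Theta_*$ and $\kappa=\kappa_0=0$ on $[0,S_1]$, where $\Theta_*'(S_1)\le c$. Suppose that the functions have been defined on $[0,S_j]$, with $\kappa=\kappa_{j-1}$ near $S_j$. Put
\[
a_j=\Theta'(S_j),\qquad \kappa_j=\frac c{a_j},\qquad \delta_j=\frac{a_j}{6j},\qquad \hat a_j=a_j-3\delta_j .
\]
Then $\kappa_j>\kappa_{j-1}$ and $(1+\kappa_j)a_j\le2c$. Stage $j$ has two parts.

(i) Use \eqref{eq:slow} with $(S,a,\delta,\kappa_-,\kappa_+)=(S_j,a_j,\delta_j,\kappa_{j-1},\kappa_j)$. That is, continue $\Theta$ so that it has the form \eqref{eq:slow} on $[2S_j,S_j']$, where $S_j'=S_je^{1/\epsilon}$, and put $\kappa=k(\tau)$. Choose $\epsilon$ so small that $2S_j$ lies in $\{\tau<\frac13\}$, that Lemma \ref{slow} applies, and that
\[
\Theta/s\le a_j\quad\text{for }\tfrac13\le\tau\le1,\qquad \lambda\le\frac{\hat a_j}{2(1+j)^2}\quad\text{on }[S_j',\infty).
\]
Note that $\Theta'(S_j')=a_j-2\delta_j>\hat a_j$.

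(ii) Choose $\Lambda_j\ge8jS_j'/\hat a_j$ and put $S_{j+1}=j\Lambda_j$. Keep $\kappa=\kappa_j$, and continue $\Theta$ so that
\begin{equation}\label{eq:episode}
\Theta(s)=\hat a_j\Lambda_j\,\Theta_*(s/\Lambda_j)+b_j\quad\text{on }[2S_j',S_{j+1}],\qquad |b_j|\le2S_j' .
\end{equation}
Then $a_{j+1}=\hat a_j/(1+j)^2$.

This completes the induction. On $[S_j',S_{j+1}']$ we have $\Theta'\ge\frac23a_{j+1}\ge\lambda$. Hence
\begin{equation}\label{eq:slope}
\Theta'\ge\lambda\quad\text{on }[S_1',\infty).
\end{equation}

Let $u^0=U(s)+s\,v_{\kappa(s)}(p)$, with $U''=1/\Theta$. The function $u^0-\sum y_i\log y_i$ is smooth on $P$, because $\Theta=\Theta_*$ and $\kappa=0$ near $s=0$. By Lemma \ref{slow} and $\Theta\le s$,
\[
D^2u^0\ge\tfrac34G_0,\qquad \partial_s^2u^0\le2/\Theta .
\]

The potential $u^0$ is positively curved everywhere. Where $\kappa$ varies, this is Lemma \ref{slow}. Where $\kappa=\kappa_j$ with $j\ge1$, we have $\Theta/s\le a_j$, since $\Theta/s$ is decreasing. So Lemma \ref{base} applies there, and it also applies where $\kappa=0$. At the origin, \eqref{eq:calabi} tends to $|Z|^2|W|^2+|\langle Z,W\rangle|^2$.

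\emph{Step 3: inserting the lenses.}
Put $\rho_j^2=\Lambda_j/\hat a_j$. Then $\Lambda_j/\rho_j^2=\hat a_j\to0$. By \eqref{eq:episode}, on $\{\frac1{4j}\le s\le j\}$ the Hessian of $\rho_j^{-2}u^0(\Lambda_j\,\cdot)$ is
\begin{equation}\label{eq:rescaled}
\frac{ds^2}{\Theta_*(s)+\beta_j}+\hat a_j\kappa_j\,s\sum\frac{dp_i^2}{1+p_i}+\hat a_j\,s\sum\frac{dp_i^2}{p_i},\qquad \beta_j=\frac{b_j}{\hat a_j\Lambda_j}.
\end{equation}
Here $|\beta_j|\le1/(4j)$ and $\hat a_j\kappa_j\to c$. So \eqref{eq:rescaled} converges to $G^0$ in $C^\infty_{\rm loc}(P^\circ)$. Define
\[
u=u^0+\sum_{j\ge j_0}\rho_j^2\,\zeta(y/\Lambda_j).
\]
The summands have disjoint supports. After rescaling, $u$ converges smoothly on the support of the $j$-th summand to $u^0_\infty+\zeta$, modulo affine functions. So for large $j_0$, the potential $u$ is positively curved and $\frac23D^2u^0\le D^2u\le2D^2u^0$. In particular $u$ is admissible. By Lemma \ref{adm}, $g_u$ is a complete K\"ahler metric on $\C^n$ with positive bisectional curvature.

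We have $\partial_s^2u\le4/\Theta$, and $\Theta(s')\ge s'\Theta(s)/s$ for $s'\le s$. Integrating along radial segments gives
\begin{equation}\label{eq:radial}
\operatorname{dist}_{g_u}(0,z)^2\le\frac{8s^2}{\Theta(s)}\le\frac{8s}{\Theta'(s)}\qquad\text{whenever }s(z)\le s .
\end{equation}

\emph{Step 4: conclusion.}
Hypotheses (a) and (b) of Lemma \ref{conv} follow from \eqref{eq:rescaled}. Hypothesis (c) is clear for $G$, and for $G_j$ it follows from the first inequality in \eqref{eq:radial} together with \eqref{eq:episode}. So $X_\infty$ is an asymptotic cone, and Step 1 proves (2). By a diagonal argument, a blow-down of an asymptotic cone is an asymptotic cone. This proves (3).

Finally, let $S=r^2\Theta'(r^2)/8$. Since $S\le r^2$, we have $\Theta'(S)\ge\Theta'(r^2)$. So \eqref{eq:radial} shows that $\{s\le S\}$ lies in the closed ball of radius $r$. By Lemma \ref{adm} and \eqref{eq:slope},
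\[
\Vol B(0,r)\ge\frac1{n!}\Big(\frac\pi4\Theta'(r^2)\Big)^nr^{2n}\ge\varepsilon(r)\,r^{2n}
\]
for large $r$. This proves (1). \qed

\section{Proof of Theorem \ref{thm:B}}\label{sec:4}

We first record a property of metric cones.

\begin{lemma}\label{null}
Suppose that an open subset of a metric cone is locally isometric to a smooth Riemannian manifold. Then at each of its points other than the vertex, there is a nonzero vector $N$ with $R(\cdot,\cdot)N=0$.
\end{lemma}

\begin{proof}
Let $f$ be half the squared distance from the vertex. By the law of cosines, $f''=1$ along every unit speed geodesic. So $f$ is $C^{1,1}$ and $\nabla^2f$ equals the metric, and hence $f$ is smooth. Differentiating once more gives $R(\cdot,\cdot)\nabla f=0$. Take $N=\nabla f$.
\end{proof}

\textbf{Proof of Theorem \ref{thm:B}.}
Define $\gamma\in(0,1)$ by $\nu=2n/(2-\gamma)$.

\emph{Step 1: a smooth metric.}
Let
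\[
h(t)=\frac{(1+t)^\gamma-1}{\gamma},\qquad h_0(t)=\frac{(1+t)^\gamma}{\gamma},\qquad u^0=\sum_{i=1}^n\phi(y_i)+\phi_0(s),
\]
where $\phi''=1/h$ and $\phi_0''=1/h_0$. The function $1/h(t)-1/t$ is smooth at $0$, and $h(t)\le t$. So $u^0$ is admissible, with $D^2u^0\ge G_0$.

Apply Lemma \ref{sum} with $\ell_i=y_i$, $\epsilon_i=1$, $\ell_0=s$ and $\epsilon_0=-1$. Both $h$ and $h_0$ are concave, and
\[
\frac{h(t)}{h'(t)}=\frac{1+t-(1+t)^{1-\gamma}}{\gamma}\le\frac t\gamma,\qquad \frac{h_0(s)}{h_0'(s)}=\frac{1+s}{\gamma}.
\]
By the Cauchy--Schwarz inequality,
\[
q(\xi,\xi)\ge\frac1{1+s}\sum_{i=1}^n\frac{h'(y_i)}{h(y_i)}|\xi_i|^2,\qquad |\xi|^2\le(n+1)\sum_{i=1}^n\frac{|\xi_i|^2}{h(y_i)} .
\]
So on each bounded subset of $P^\circ$, formula \eqref{eq:sum} bounds $\BK(\xi,\eta)$ below by a positive multiple of $|\xi|^2|\eta|^2$. By continuity, $u^0$ is positively curved on all of $\C^n$.

\emph{Step 2: its blow-down.}
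Put $\Lambda_j=2^j$ and $\rho_j^2=2^{j(2-\gamma)}$. The Hessian of $\rho_j^{-2}u^0(\Lambda_j\,\cdot)$ is
\begin{equation}\label{eq:blow}
\sum\frac{\Lambda_j^\gamma\,dy_i^2}{h(\Lambda_jy_i)}+\frac{\Lambda_j^\gamma\,ds^2}{h_0(\Lambda_js)} .
\end{equation}
It converges in $C^\infty_{\rm loc}(P^\circ)$ to
\[
G^0=D^2u^0_\infty=\gamma\Big(\sum y_i^{-\gamma}dy_i^2+s^{-\gamma}ds^2\Big),
\]
where $u_\infty^0$ is a positive multiple of $\sum y_i^{2-\gamma}+s^{2-\gamma}$. For $u_\infty^0$ we have $h_k(t)=t^\gamma/\gamma$ and
\[
q(\xi,\xi)=\gamma\Big(\sum\frac{|\xi_i|^2}{y_i}-\frac{|\sum\xi_i|^2}{s}\Big)\ge0,
\]
with equality only when $\xi\in\C y$.

If neither $\xi$ nor $\eta$ lies in $\C y$, the second term of \eqref{eq:sum} is positive. Otherwise one of them has all its components nonzero, and the first term is positive because $h_k''<0$. Thus $u^0_\infty$ is positively curved on $P^\circ$, \emph{including in the radial direction}.

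\emph{Step 3: a self-similar perturbation.}
Fix $y^*\in P^\circ$ with $s(y^*)=\frac32$. Let $E$ be the $G^0$-unit vector at $y^*$ in the direction of $y^*$, and let $\mu=G^0_{y^*}(E,\cdot)$. Choose a smooth function $\zeta_0$ with compact support in $P^\circ\cap\{1<s<2\}$ that equals $-\frac16\mu(y-y^*)^3$ near $y^*$.

Fix $t>0$ so small that, with $\zeta=t\zeta_0$, the potential $u_\infty^0+\zeta$ is positively curved and $-\frac14G^0\le D^2\zeta\le\frac14G^0$. Put
\[
u=u^0+\sum_{j\ge j_0}\rho_j^2\,\zeta(2^{-j}y),\qquad G=G^0+\sum_{j\in\mathbb Z}D^2\big(\rho_j^2\,\zeta(2^{-j}y)\big).
\]
The summands have disjoint supports. By the smooth convergence of \eqref{eq:blow}, for large $j_0$ the potential $u$ is positively curved and $\frac12D^2u^0\le D^2u\le2D^2u^0$. So $g_u$ is a complete K\"ahler metric on $\C^n$ with positive bisectional curvature.

Concavity gives $h(sp_i)\ge p_ih(s)$, so $\partial_s^2u\le4/h(s)$. Also $D^2u\ge ds^2/(2h_0)$. Therefore
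\begin{equation}\label{eq:dist}
C^{-1}(1+s)^{1-\gamma/2}\le1+\operatorname{dist}_{g_u}(0,\cdot)\le C(1+s)^{1-\gamma/2}.
\end{equation}
With Lemma \ref{adm}, this proves (1).

We check the hypotheses of Lemma \ref{conv}. Condition (a) follows from \eqref{eq:blow}. The lower bounds in (b) follow from $h(t)\le t^\gamma/\gamma$ and the uniform convergence of the last coefficient of \eqref{eq:blow} on $A_N$. The upper bound follows from $h(\Lambda_jy_i)\ge(y_i/N)\,h(\Lambda_jN)$. Condition (c) follows from \eqref{eq:dist} and from the comparison of $G$ with the homogeneous metric $G^0$.

Hence the completion $X$ of $(P^\circ,G)$ is the limit along the scales $\rho_j/\sqrt2$. These scales form a geometric sequence, so the asymptotic cones are exactly the rescalings of $X$. The map $y\mapsto2y$ multiplies $G$ by $2^{2-\gamma}$. This proves (2).

\emph{Step 4: the curvature of $X$.}
For a Hessian metric with cubic form $A$, the sectional curvature of the plane spanned by orthonormal vectors $E,Y$ is
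\[
K(E,Y)=\tfrac14\Big(|A(E,Y,\cdot)|^2-\langle A(E,E,\cdot),A(Y,Y,\cdot)\rangle\Big),
\]
see \cite{Shm07}. At $y^*$ we have $G=G^0$ and $A=D^3u^0_\infty-t\,\mu^{\otimes3}$. Since $G^0$ has coefficients homogeneous of degree $-\gamma$,
\[
D^3u_\infty^0(E,\cdot,\cdot)=-\beta G^0,\qquad \beta=\gamma/|y^*|_{G^0}>0 .
\]
So for every unit vector $Y\perp E$,
\begin{equation}\label{eq:neg}
K(E,Y)=\tfrac14\big(\beta^2-\beta(\beta+t)\big)=-\tfrac14\beta t<0 .
\end{equation}

Suppose that $R(\cdot,\cdot)N=0$ at $y^*$, and write $N=\alpha E+Y$ with $Y\perp E$. Then $R(Y,E,E,N)=0$, so $Y=0$ by \eqref{eq:neg}. A second use of \eqref{eq:neg} gives $\alpha=0$. By self-similarity the same holds at each of the points $2^jy^*$, and at most one of them can be a vertex. By Lemma \ref{null}, $X$ is not a metric cone.

Finally, \eqref{eq:neg} shows that at $2^{-j}y^*$ there is a plane of curvature $-2^{j(2-\gamma)}\beta t/4$. These points converge to the base point, and the curvatures tend to $-\infty$. This proves (3). \qed

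\section{Further discussion}\label{sec:5}

We close with three questions that the constructions leave open.

1. Theorem \ref{thm:B} does not cover the smallest exponent $\nu=n$. As $\gamma\to0$ the positivity found in Step 2 degenerates, and so does the permitted size of the perturbation. Are the asymptotic cones metric cones when the bisectional curvature is positive and $\Vol B(o,r)\le Cr^n$?

2. In Theorem \ref{thm:A}, the number of dyadic scales used to reopen the cross-section is not bounded from stage to stage. So the construction gives a non-polar cone at infinity, but it does not give a non-polar tangent cone at a point of a limit space. Can the latter occur under a lower bound on bisectional curvature?

3. The cones described in Theorems \ref{thm:A} and \ref{thm:B} have dimension at most $n$. We do not know whether this bound holds for all positively curved K\"ahler $n$-folds of non-maximal volume growth. Nor do we know whether a line in one asymptotic cone forces a K\"ahler manifold of nonnegative bisectional curvature to split, as it does under nonnegative sectional curvature.

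\begin{thebibliography}{OAI26}

\bibitem[Abr03]{Abr03} M. Abreu, \emph{K\"ahler geometry of toric manifolds in symplectic coordinates}, Fields Inst. Commun. \textbf{35} (2003), 1--24.

\bibitem[Cal79]{Cal79} E. Calabi, \emph{M\'etriques k\"ahl\'eriennes et fibr\'es holomorphes}, Ann. Sci. \'Ecole Norm. Sup. \textbf{12} (1979), 269--294.

\bibitem[CC96]{CC96} J. Cheeger and T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. \textbf{144} (1996), 189--237.

\bibitem[CC97]{CC97} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. \textbf{46} (1997), 406--480.

\bibitem[CZ05]{CZ05} B.-L. Chen and X.-P. Zhu, \emph{Volume growth and curvature decay of positively curved K\"ahler manifolds}, Q. J. Pure Appl. Math. \textbf{1} (2005), 68--108.

\bibitem[CN13]{CN13} T. H. Colding and A. Naber, \emph{Characterization of tangent cones of noncollapsed limits with lower Ricci bounds and applications}, Geom. Funct. Anal. \textbf{23} (2013), 134--148.

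\bibitem[DZ26]{DZ26} J. Dai and W. Zhang, \emph{A complete K\"ahler metric on $\C^n$ of nonnegative Ricci curvature with Euclidean volume growth and nonunique asymptotic cone}, arXiv:2610.32734.

\bibitem[Gui94]{Gui94} V. Guillemin, \emph{Kaehler structures on toric varieties}, J. Differential Geom. \textbf{40} (1994), 285--309.

\bibitem[Hat17]{Hat17} K. Hattori, \emph{The nonuniqueness of the tangent cones at infinity of Ricci-flat manifolds}, Geom. Topol. \textbf{21} (2017), 2683--2723.

\bibitem[HS02]{HS02} A. D. Hwang and M. A. Singer, \emph{A momentum construction for circle-invariant K\"ahler metrics}, Trans. Amer. Math. Soc. \textbf{354} (2002), 2285--2325.

\bibitem[Kas88]{Kas88} A. Kasue, \emph{A compactification of a manifold with asymptotically nonnegative curvature}, Ann. Sci. \'Ecole Norm. Sup. \textbf{21} (1988), 593--622.

\bibitem[Kob87]{Kob87} S. Kobayashi, \emph{Submersions of CR submanifolds}, T\^ohoku Math. J. \textbf{39} (1987), 95--100.

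\bibitem[Liu16]{Liu16} G. Liu, \emph{Three-circle theorem and dimension estimate for holomorphic functions on K\"ahler manifolds}, Duke Math. J. \textbf{165} (2016), 2899--2919.

\bibitem[Liu19]{Liu19} G. Liu, \emph{On Yau's uniformization conjecture}, Camb. J. Math. \textbf{7} (2019), 33--70.

\bibitem[Lot21]{Lot21} J. Lott, \emph{Comparison geometry of holomorphic bisectional curvature for K\"ahler manifolds and limit spaces}, Duke Math. J. \textbf{170} (2021), 3039--3071.

\bibitem[Men00]{Men00} X. Menguy, \emph{Examples of nonpolar limit spaces}, Amer. J. Math. \textbf{122} (2000), 927--937.

\bibitem[OAI26]{OAI26} OpenAI, \emph{Uniformization of complete K\"ahler manifolds with positive bisectional curvature}, preprint, September 2026, github.com/openai/math.

\bibitem[PW22]{PW22} J. Pan and G. Wei, \emph{Examples of Ricci limit spaces with non-integer Hausdorff dimension}, Geom. Funct. Anal. \textbf{32} (2022), 676--685.

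\bibitem[Shm07]{Shm07} H. Shima, \emph{The geometry of Hessian structures}, World Scientific, 2007.

\bibitem[Sor00]{Sor00} C. Sormani, \emph{Nonnegative Ricci curvature, small linear diameter growth and finite generation of fundamental groups}, J. Differential Geom. \textbf{54} (2000), 547--559.

\bibitem[Wu79]{Wu79} H. Wu, \emph{An elementary method in the study of nonnegative curvature}, Acta Math. \textbf{142} (1979), 57--78.

\bibitem[WZ11]{WZ11} H. Wu and F. Zheng, \emph{Examples of positively curved complete K\"ahler manifolds}, Geometry and analysis, No. 1, Adv. Lect. Math. \textbf{17}, Int. Press, 2011, 517--542.

\bibitem[Yau91]{Yau91} S.-T. Yau, \emph{A review of complex differential geometry}, Proc. Sympos. Pure Math. \textbf{52}, Part 2, Amer. Math. Soc., 1991, 619--625.

\end{thebibliography}
\end{document}
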